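\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Estimates of all orders]{Estimates of all orders and partial regularity\\ for stable transition layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stable solutions of the singularly perturbed Allen--Cahn equation which have one almost horizontal level set. In dimensions $n\le10$, all derivatives of the second fundamental form of the level sets are bounded, uniformly in $\eps$ and in the number of layers, and all derivatives of the mean curvature are $O(\eps)$. In every dimension we obtain $L^q$ curvature bounds for $q<10$. If $n\ge11$ and the number of layers is bounded, the pointwise estimates hold outside a closed set of dimension at most $n-11$, and this dimension is attained. These results answer two questions of Wang and Wei. The proof uses the maximum principle for Modica's discrepancy in place of a Lyapunov--Schmidt reduction.
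\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $n\ge2$. Write $x=(x',x_n)$, $\nabla'=\nabla_{x'}$ and $\Cy_r=\{|x'|<r,\ |x_n|<r\}$. We study the level sets of solutions of
\begin{equation}\label{AC}
\eps\Delta u_\eps=\eps^{-1}W'(u_\eps),\qquad |u_\eps|<1\quad\text{in }\Cy_1\subset\R^n .
\end{equation}
The potential $W\in C^3([-1,1])$ is assumed to satisfy
\begin{itemize}
\item $W>0$ in $(-1,1)$, $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)=1$;
\item $0$ is its only critical point in $(-1,1)$, and $W''(0)<0$.
\end{itemize}
These are the assumptions of \cite{WW}, where the last inequality is used as the instability of the constant solution $0$. Let $g$ be the solution of $g''=W'(g)$ with $g(0)=0$ and $g(\pm\infty)=\pm1$. We call $u_\eps$ stable if
\[
\int \eps^2|\nabla\phi|^2+W''(u_\eps)\phi^2\ge0\qquad\text{for all }\phi\in C^1_c(\Cy_1).
\]
Where the gradient does not vanish, put $\nu=\nabla u_\eps/|\nabla u_\eps|$. Let $A$ and $H=\Div\nu$ be the second fundamental form and the mean curvature of the level sets.

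Wang and Wei \cite{WW} proved that, for stable solutions and $n\le 10$, a bound on $|\nabla\nu|$ in the transition region implies a uniform $C^\theta$ bound on $A$. Earlier versions for $n=2$ and $n=3$ are in \cite{WW0} and \cite{CM}. They also showed $|H|\le C\eps(\log|\log\eps|)^2$, which became $|H|\le C\eps$ in the published version. Their estimate is an ingredient of the recent classification results in \cite{FSS,CFFFS,L1,L2}. In particular, Liu, Luo, Wang, Wei, Wei and Wu \cite{L2} obtain the same $C^{2,\theta}$ regularity from weak convergence to a hyperplane.

Two problems were raised in \cite[Remark 1.4]{WW}. The first is to obtain estimates of higher order, which was left open even for one layer. The second is to prove second order estimates for $n\ge11$ outside a set of dimension at most $n-10$. We solve both. No curvature bound is assumed; our hypothesis is that, for one value $t_0\in[-1+b,1-b]$,
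\begin{equation}\label{F}
\eps|\nabla'u_\eps|\le\eta\qquad\text{on }\{u_\eps=t_0\}.
\end{equation}
A \emph{layer} is a component of $\{u_\eps=0\}\cap\Cy_{7/8}$ that meets $\Cy_{3/4}$. If $\eta$ and $\eps$ are small, the layers are graphs with small slope and the level sets below are regular (Section \ref{s2}).

\begin{thm}\label{T1}
Let $n\le10$ and $b\in(0,1)$. There are $\eta,\eps_*>0$, depending only on $n,W,b$, with the following property. Let $\eps\le\eps_*$ and let $u_\eps$ be a stable solution of \eqref{AC} satisfying \eqref{F}. Then in $\Cy_{1/2}$ distinct layers are at least $2\eps|\log\eps|-C\eps$ apart, and every level set $\{u_\eps=t\}$ with $|t|\le1-b$ satisfies
\begin{equation}\label{E2}
\|A\|_{C^\theta}\le C_\theta\quad(0<\theta<1),\qquad |H|\le C\eps .
\end{equation}
If $W\in C^\infty([-1,1])$, then for every $k\ge0$
\begin{equation}\label{Ek}
|\nabla^kA|\le C_k,\qquad |\nabla^kH|\le C_k\eps .
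\end{equation}
The constants depend only on $n,W,b$ and their subscripts.
\end{thm}

\begin{thm}\label{T2}
Let $n\ge2$, $b\in(0,1)$ and $p\in[3,5)$. There are $\eta,\eps_*,C>0$, depending only on $n,W,b,p$, such that the following holds for stable solutions satisfying \eqref{F} with $\eps\le\eps_*$.
\begin{itemize}
\item[(i)] Every layer $\Gamma_\alpha$ satisfies $\int_{\Gamma_\alpha\cap\Cy_{1/2}}|A|^{2p}+|H/\eps|^p\le C$.
\item[(ii)] Suppose that there are at most $Q$ layers, and let $0<r<1/100$. There is a union of at most $CQr^{2p+1-n}$ balls of radius $r$ such that, for every $x\in\Cy_{1/2}$ outside it, the level sets with $|t|\le1-b$ satisfy
\[
|A|+r^\theta[A]_{C^\theta}\le C_\theta r^{-1},\qquad |H|\le C\eps r^{-2}\qquad\text{in }B_{r/2}(x).
\]
If $W$ is smooth, they also satisfy $|\nabla^kA|\le C_kr^{-1-k}$ and $|\nabla^kH|\le C_k\eps r^{-2-k}$ there.
\end{itemize}
\end{thm}

We record two consequences. Case (a) of the first contains the hypothesis of \cite[Theorem 1.1]{WW}.

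\begin{coro}\label{C1}
Let $W$ be smooth and $n\le10$. Let $u_\eps$, $\eps\to0$, be stable solutions in $B_1$. Then \eqref{Ek} holds locally uniformly in each of the following cases:
\begin{itemize}
\item[(a)] $0$ is a regular value of $u_\eps$, and $|A|$ is uniformly bounded on $\{u_\eps=0\}$;
\item[(b)] $\eps|\nabla u_\eps|^2dx\rightharpoonup Q\,(\int g'^2)\,\mathcal H^{n-1}\lfloor\{x_n=0\}$ for a positive integer $Q$;
\item[(c)] $n\le7$ and $W(u)=(1-u^2)^2/8$, with no further assumption.
\end{itemize}
\end{coro}

\begin{coro}\label{C2}
Let $n\ge11$, and let $u_\eps$, $\eps\to0$, be stable solutions of \eqref{AC}. Assume that, for some $t_\eps\in[-1+b,1-b]$, the set $\{u_\eps=t_\eps\}$ consists of $Q$ disjoint $C^1$ graphs over $\{|x'|<1\}$, contained in $\{|x_n|<1/2\}$, whose gradients have a common modulus of continuity. Then there are a subsequence and a relatively closed set $\Sigma\subset\Cy_1$ with
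\[
\dim_{\mathcal H}\Sigma\le n-11
\]
such that \eqref{E2}, and \eqref{Ek} if $W$ is smooth, hold locally uniformly in $\Cy_1\setminus\Sigma$.
\end{coro}

\begin{rmk}
\begin{itemize}
\item The factor $\eps$ in \eqref{Ek} is optimal. By Lemma \ref{expansion}, the mean curvatures of the levels $s$ and $t$ near a layer differ by $\eps(g^{-1}(t)-g^{-1}(s))|A|^2+o(\eps)$.
\item The bound $n\le10$ in Theorem \ref{T1}, the range $p<5$ in Theorem \ref{T2}(i) and the number $n-11$ in Corollary \ref{C2} are optimal; see Appendix \ref{app}. In that example it is the mean curvature and separation estimates that fail. For the failure of the H\"older bound on $A$, see the discussion of \cite{ADW} in \cite[Remark 1.4]{WW}.
\item For $n\ge8$ some flatness assumption is necessary, because of the stable solutions asymptotic to minimal cones in \cite{PW}.
\item Cases (b) and (c) of Corollary \ref{C1} use the recent preprints \cite{L2} and \cite{OA,HLW}, respectively. The other results are independent of them.
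\item We do not prove that $\Sigma$ has locally finite $(n-11)$-dimensional measure, and we do not treat Riemannian metrics.
\end{itemize}
\end{rmk}

\subsection{Outline of proof}
The overall scheme, a Toda system for the layers followed by its stability inequality, is that of Wang and Wei. Our reduction is different, and does not use their estimates.

\medskip\noindent{\bf Step 1. The Toda system.}
Modica's discrepancy $P=W(u)-\frac12|\nabla u|^2$ solves an elliptic equation without zeroth order term \cite{Mo}. Its normal derivative gives the mean curvature, and its value between two layers gives their interaction. Barriers for $P$ therefore yield the Toda system (Section \ref{s3}). The error is bounded at each point by a weighted supremum of the nearby curvatures and interactions, so it can be estimated in $L^p$. The test function $\sqrt{2W(u)}$ gives the reduced stability inequality (Section \ref{s4}).

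Barriers for a discrepancy were used for a free boundary model by An-Lacroix \cite{An}. For the quartic potential, the discrepancy and this test function are used by Long and Zou \cite{LZ}, in the framework of \cite{OA}.

\medskip\noindent{\bf Step 2. Distance bound.}
Farina's argument \cite{Fa} and the Calder\'on--Zygmund inequality bound curvature and interaction simultaneously. A version of Wang's decay estimate \cite{Wa} then gives pointwise bounds (Section \ref{s5}). As in \cite{CM,WW}, we use the true distance between layers. The passage from $L^p$ to pointwise bounds for $n\le10$ is also related to the argument in \cite{DDPS}.

\medskip\noindent{\bf Step 3. Higher derivatives.}
Bounds on the graphs control tangential derivatives of $u$. These control tangential derivatives of $P$, hence of $H$, and Schauder theory returns one more derivative of the graphs. The induction loses an arbitrarily small power of $\eps$, which we remove using the positivity of the gap between layers (Section \ref{s6}).

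\medskip
We put $m=n-1$. Constants, including those in $\lesssim$, $\approx$ and $O(\cdot)$, depend only on $n,W,b$ and on the exponents and orders of differentiation under discussion. The letter $\omega$ denotes a positive quantity, changing from line to line, which tends to $0$ as $(\eta,\eps)\to0$, uniformly over all solutions. Standard elliptic estimates are taken from \cite{GT}.

\section{Preliminary analysis}\label{s2}

Let $R=\eps^{-1}$ and $u(x)=u_\eps(\eps x)$, so that $\Delta u=W'(u)$ in $\Cy_R$. Set
\[
v=1-|u|,\qquad \xi=\sqrt{2W},\qquad P=W(u)-\tfrac12|\nabla u|^2,\qquad L=\Delta-W''(u).
\]
The function $\xi''$ is bounded and $\xi\xi''=W''-W'^2/(2W)$ is Lipschitz. We have $g'=\xi(g)\approx e^{-|z|}$ and
\[
1\mp g(\pm z)=c_\pm e^{-z}+O(e^{-2z})\qquad(z\to+\infty)
\]
with $c_\pm>0$; this expansion may be differentiated twice. Put
\[
\sigma=\int g'^2,\qquad z_0=\sigma^{-1}\int zg'(z)^2dz,\qquad a_\pm=2c_\pm^2/\sigma .
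\]
Apply Harnack's inequality and Schauder estimates to $1\pm u$. In the interior, $v$ is comparable on unit balls and $|\nabla^ju|\lesssim v$ for $1\le j\le3$, and for all $j\ge1$ if $W$ is smooth. In particular $|P|\lesssim v^2$. For a function $\Theta$ of $u$,
\begin{equation}\label{LF}
L\Theta(u)=\big[\xi(\xi\Theta')'-W''\Theta\big](u)-2P\,\Theta''(u).\qquad\text{In particular }L\xi(u)=-2P\xi''(u).
\end{equation}

\begin{lem}\label{liou}
Let $u:\R^n\to[-1,1]$ be a stable solution with $\nabla'u=0$ on $\{u=t_0\}$, where $|t_0|<1$. Then $u\equiv\pm1$ or $u=g(\pm x_n+c)$.
\end{lem}
\begin{proof}
Let $T=\{W''(u)<1/2\}$ and $\zeta=e^{-\tau|x|}$, with $\tau>0$ small. Note that a nonconstant stable solution of one variable is a heteroclinic, since periodic solutions are unstable.

{\bf Step 1.} \emph{Every stable entire solution other than $\pm1$ has $\sup u=1$ and $\inf u=-1$.}
Such a solution is nonconstant, because $W''(0)<0$. Testing $L\partial_iu=0$ with $\zeta^2\partial_iu$ gives $\int W''(u)|\nabla u|^2\zeta^2\le\tau^2\int|\nabla u|^2\zeta^2$. Hence $0<\int|\nabla u|^2\zeta^2\lesssim\int_T\zeta^2$. The inequality of Sternberg and Zumbrun \cite{SZ},
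\[
\int|\nabla\nu|^2|\nabla u|^2\zeta^2\le\int|\nabla u|^2|\nabla\zeta|^2,
\]
and Fubini's theorem now give a point $x_\tau\in T$ with $\int_{B_1(x_\tau)}|\nabla\nu|^2|\nabla u|^2\lesssim\tau^2$. As $\tau\to0$, a subsequence of $u(x_\tau+\cdot)$ converges to a nonconstant stable solution whose normal is constant on some open set. By unique continuation the limit is one dimensional, hence a heteroclinic. This proves the claim.

{\bf Step 2.} Let $u\not\equiv\pm1$. By Step 1 and compactness, there is $r_0$ such that $B_{r_0}(x)$ contains a ball of radius $1/r_0$ on which $u<t_0$, for every $x\in T$. For $i<n$, the function $\psi=\zeta\,\partial_iu\,1_{\{u>t_0\}}$ is Lipschitz, and the equation for $\partial_iu$ gives
\[
\mathcal Q(\psi):=\int|\nabla\psi|^2+W''(u)\psi^2=\tau^2\int\psi^2 .
\]
Stability provides $\varphi>0$ with $L\varphi=0$, and $\mathcal Q(\psi)=\int\varphi^2|\nabla(\psi/\varphi)|^2$. The Harnack and Poincar\'e inequalities on the balls $B_{r_0}(x)$, $x\in T$, give $\int_T\psi^2\lesssim\mathcal Q(\psi)$. Also $\frac12\int\psi^2\le\mathcal Q(\psi)+C\int_T\psi^2$. Thus $\psi=0$ for small $\tau$. So $\nabla'u$ vanishes on the nonempty open set $\{u>t_0\}$, and therefore everywhere.
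\end{proof}

From now on $u$ is stable and satisfies \eqref{F}.

\begin{lem}\label{struct}
For every $x\in\Cy_{9R/10}$, the function $u$ is $\omega$-close in $C^2(B_{1/\omega}(x))$ to $\pm1$ or to some $g(\pm x_n+c)$.
\end{lem}
\begin{proof}
Otherwise take a limit of translates, with $\eta,\eps\to0$. A noncritical point of the limiting level set is a limit of points at which \eqref{F} holds. Hence Lemma \ref{liou} applies to the limit.
\end{proof}

It follows that the layers are ordered graphs $\Gamma_\alpha=\{x_n=f_\alpha(x')\}$ over $\{|x'|<7R/8\}$. They have $|\nabla f_\alpha|+|\nabla^2f_\alpha|\le\omega$ and are at least $1/\omega$ apart. The set $\{|u|\le1-b\}$ lies within bounded distance of the zero set, $|\partial_nu|\gtrsim1$ on it, and $|P|\le\omega v$. Far from the zero set we have $\Delta v\ge0.99v$, so comparison with radial solutions gives
\begin{equation}\label{decay}
v\lesssim e^{-0.95d}\quad\text{in }\Cy_{3R/4},\qquad d=\min\{\operatorname{dist}(\cdot,\{u=0\}),R/10\}.
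\end{equation}

Put $\Gamma=\{u=0\}\cap\Cy_{3R/4}$ and $\D=\Cy_{7R/10}$. For $x$ on a layer, let $\rho^\pm(x)$ be the distance from $x$ to the next layer on the side where $\pm u>0$, or $+\infty$ if there is none. Define
\[
V^\pm=a_\pm e^{-\rho^\pm},\qquad V=V^++V^-,\qquad G=|A|^2+V .
\]
Then $G\le\omega$. Replacing $u$ by $-u$ and $W(u)$ by $W(-u)$ exchanges the two signs, so we often treat only one of them.

\begin{lem}\label{mp}
For $\lambda_0<1$ there are $\tau_0,C>0$ with the following property. Let $\Omega\subset\{u\ne0\}\cap\Cy_{9R/10}$ be open, with $|P|\le\tau_0v$ in $\Omega$. Let $\Phi$ be a finite sum of functions $Mv^\lambda e^{\tau|x-x_0|}$ with $M>0$, $0\le\lambda\le\lambda_0$ and $0\le\tau\le\tau_0$. If
\[
|L\phi|\le\Phi+\tau_0|\phi|\ \text{ in }\Omega,\qquad|\phi|\le\Phi\ \text{ on }\partial\Omega,
\]
then $|\phi|\le C\Phi$ in $\Omega$.
\end{lem}
\begin{proof}
Assume $u>0$ in $\Omega$. By concavity, $Lv^\lambda\le(\lambda-1+Cv)v^\lambda$. Fix $b_0>0$ with $4Cb_0\le1-\lambda_0$, and define $k(u)$ by $k(0)=1$ and $\xi^3k'=(1-b_0-u)_+^2$. By \eqref{LF},
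\[
L(\xi k)=(\xi^3k')'-2P(\xi k)''=-2(1-b_0-u)_++O(\tau_0v).
\]
Take $K$ large and then $\tau_0$ small. Then $\psi=v^\lambda+K\xi k$ satisfies $\psi\approx v^\lambda$, $|\nabla\psi|\lesssim\psi$ and $L\psi\le-c\psi$. After decreasing $\tau_0$, we can multiply by $\exp(\tau\sqrt{1+|x-x_0|^2})$ and sum, to get $\Psi\approx\Phi$ with $L\Psi\le-2\tau_0\Psi$. Now evaluate the inequality for $\phi$ at a maximum point of $|\phi|/\Psi$.
\end{proof}

\section{A Toda system}\label{s3}

Fix $N=n+10$ and $\gamma=1/(4N)$. In this section $x_0\in\Gamma\cap\D$, the number $\mu\ge R^{-N/2}$ is small, and $0<\kappa\le\mu$. We assume that
\begin{equation}\label{hyp}
G\le\mu^2(1+|x-x_0|)^N,\qquad|A|^2\le\kappa^2(1+|x-x_0|)^N\qquad\text{on }\Gamma\cap B_{\mu^{-1/N}}(x_0).
\end{equation}
Use orthonormal coordinates $(y,z)$ centered at $x_0$ with $e_z=\nu(x_0)$. Write
\[
\ell=|\log\mu|,\qquad z_*=(1-\gamma/2)\ell .
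\]
Unless an argument is shown, $\rho^\pm$ and $V^\pm$ are evaluated at $x_0$. Thus $\rho^\pm\ge2\ell-C$.

\subsection{Approximation by one dimensional profiles}

\begin{lem}\label{flat}
Every layer meeting $B_{\ell^2}$ is, over $\{|y|\le2\ell^2\}$, a graph whose slope and oscillation are at most $\mu^{3\gamma}$.
\end{lem}
\begin{proof}
Let $s=\mu^{-1/N}$. Over $\{|y|\le s/2\}$ these graphs have second derivatives $O(\mu^{1/2})$. The difference between one of them and the graph through $x_0$ has a fixed sign, and is $O(\ell^2)$ at $y=0$. By Taylor's formula its gradient at $0$ is $O(\ell^2/s+s\mu^{1/2})=O(\ell^2\mu^{4\gamma})$. The lemma follows.
\end{proof}

\begin{lem}\label{profile}
Let $\bar u=g(z)+g(\rho^+-z)-1$. In the part of $B_{\ell^2/4}$ between the layer through $x_0$ and the next layer on the positive side,
\begin{equation}\label{ubar}
|u-\bar u|\lesssim\mu^{2\gamma}(1-\bar u)+\mu^2 .
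\end{equation}
For $|y|\le\ell^2/5$ we have
\begin{align}
|\nabla^j(u-g(z))|&\lesssim(\mu^{2\gamma}+\mu^2e^{2|z|})e^{-|z|}&&\text{if }|z|\le\ell+1,\ j\le2,\label{ug}\\
P&=\sigma V^\pm+O(\mu^{2+\gamma})&&\text{if }z=\pm z_*,\label{Pb}\\
|\nabla_yu|&\lesssim\mu^{1+\gamma}&&\text{if }|z|=z_*+2.\label{wb}
\end{align}
\end{lem}
\begin{proof}
Let $\Omega$ be the part of that gap in $B_{\ell^2/2}$, and let $\phi=u-\bar u$. By Lemmas \ref{struct} and \ref{flat} and by \eqref{decay}, $\phi$ is uniformly small in $\Omega$. Moreover $\phi=O(\mu^{3\gamma})$ on $\partial\Omega\cap\Gamma$. Since $W'\in C^2$ and $W'(1)=0$,
\[
\Delta\bar u-W'(\bar u)=O\big((1-g(z))(1-g(\rho^+-z))\big)=O(\mu^2),
\]
and the derivative of this expression obeys the same bound. Thus $|L\phi|\lesssim\phi^2+\mu^2$. Apply Lemma \ref{mp} with
\[
\Phi=C\big(\mu^{3\gamma}v^{1-\gamma/2}+\mu^2+e^{\tau_0(|x|-\ell^2/2)}\big).
\]
Considering separately $v\ge\mu^2$ and $v\le\mu^2$, we get $|\phi|\lesssim\mu^{2\gamma}v+\mu^2$ in $\Omega\cap B_{\ell^2/4}$. This is \eqref{ubar}. By interior estimates, $\nabla\phi$ and $\nabla^2\phi$ satisfy the same bound for $1\le z\le\ell+1$. Together with the corresponding statement on the negative side, and interior estimates for $u-g(z)$ near $z=0$, this gives \eqref{ug} and \eqref{wb}.

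At $z=z_*$ we have $1-\bar u\approx\mu^{1-\gamma/2}$, and $1-\bar u=c_+(e^{-z}+e^{z-\rho^+})$ up to quadratic terms. Hence $W(\bar u)-\frac12\bar u_z^2=2c_+^2e^{-\rho^+}+O((1-\bar u)^3)$, and \eqref{Pb} follows.
\end{proof}

\subsection{The discrepancy}
Direct differentiation gives $\Delta P=W'(u)^2-|\nabla^2u|^2$. Where $\nabla u\neq0$, we have $|\nabla^2u|^2=|\nabla|\nabla u||^2+|\nabla\nu|^2|\nabla u|^2$ and $\nabla P=|\nabla u|(W'(u)\nu-\nabla|\nabla u|)$. Therefore
\begin{gather}
\mathcal LP:=\Delta P-\mathbf b\cdot\nabla P=-|\nabla\nu|^2|\nabla u|^2,\qquad\mathbf b=\frac{W'(u)\nu+\nabla|\nabla u|}{|\nabla u|},\label{Peq}\\
\nabla P=|\nabla u|^2\,(H\nu-\nabla_\nu\nu).\label{PH}
\end{gather}
By \eqref{ug}, for $|y|\le\ell^2/5$ and $|z|\le\ell-\sqrt\ell$,
\begin{equation}\label{drift}
\mathbf b=2(g''/g')e_z+O(\mu^{2\gamma}+\mu^2e^{2|z|}).
\end{equation}

\begin{lem}\label{mp2}
There is a constant $\tau_1\in(0,1/2]$ with the following property. Let $T\le\ell-\sqrt\ell$. Suppose that in $\{|y|<\ell^2/8,\ |z|<T\}$
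\[
|\phi|\lesssim1,\qquad|\mathcal L\phi|\le M_1e^{-|z|+\tau_1|y|}+M_2,
\]
and that $|\phi|\le M_2$ on $|z|=T$. Then $|\phi|\lesssim M_1e^{-|z|+\tau_1|y|}+\ell^2M_2+e^{-c\ell^2}$ for $|y|\le\ell$.
\end{lem}
\begin{proof}
We have $(\partial_z^2-2(g''/g')\partial_z)(1-g^2)=-2g'^2+2gg''\le-c(1-g^2)$, because $gg''=gW'(g)\le0$. Also $zg''\le0$. The error in \eqref{drift} is $o(1/\ell)$. So for small $\tau_1$ the functions
\[
\Psi_1=(1-g^2)e^{\tau_1\sqrt{1+|y|^2}},\qquad\Psi_2=2\ell^2-z^2
\]
satisfy $\mathcal L\Psi_1\le-c\Psi_1$ and $\mathcal L\Psi_2\le-1$. Compare $\pm\phi$ with $C(M_1+e^{\ell-\tau_1\ell^2/8})\Psi_1+M_2\Psi_2$.
\end{proof}

\begin{prop}\label{toda}
Let $\bar P(z)=\sigma V^-+(V^+-V^-)\int_{-\infty}^zg'^2$. Then
\begin{equation}\label{PPbar}
|P-\bar P|\lesssim\kappa^2e^{-|z|+|y|/2}+\mu^{2+\gamma/2}\qquad\text{for }|y|\le\ell,\ |z|\le z_*.
\end{equation}
In each ball of fixed radius about $x_0$,
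\begin{equation}\label{local}
|H-V^++V^-|\lesssim\kappa^2+\mu^{2+\gamma/2},\qquad|\nabla H|\lesssim\mu^2,\qquad|\nabla\nu|+|\nabla^2\nu|\lesssim\kappa+\mu^{1+\gamma}.
\end{equation}
\end{prop}
\begin{proof}
The functions $\partial_{y_i}u$ solve $L\partial_{y_i}u=0$. By \eqref{hyp} they are $O(\kappa(1+|y|)^{N/2+1})$ on the layer through $x_0$. Apply Lemma \ref{mp} on both sides of this layer in $\{|y|<\ell^2/5,\ |z|<z_*+2\}$, using \eqref{wb} and
\[
\Phi=C\big(\kappa v^{3/4}e^{\tau|x|}+\mu^{1+\gamma}+e^{\tau(|x|-\ell^2/5)}\big),\qquad\tau=\min\{\tau_0,\tau_1/2\}.
\]
With interior estimates we obtain, for $|y|\le\ell^2/8$ and $|z|\le z_*$,
\[
\sum_{j\le2}|\nabla^j\nabla_yu|\lesssim\kappa e^{-|z|/2+\tau_1|y|/2}+\mu^{1+\gamma}.
\]
Here $u_z\approx v$, and $\nu$ is a smooth function of $\nabla_yu/u_z$. This gives the last estimate in \eqref{local}, as well as
\[
|\nabla\nu|^2|\nabla u|^2\lesssim\kappa^2e^{-|z|+\tau_1|y|}+\mu^{2+2\gamma}.
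\]
By \eqref{drift}, $\mathcal L\bar P=O(\mu^{2+\gamma})$ for $|z|\le z_*$. By \eqref{Pb}, $P-\bar P=O(\mu^{2+\gamma})$ on $|z|=z_*$. So Lemma \ref{mp2} gives \eqref{PPbar}.

On a fixed ball, interior estimates for \eqref{Peq} now give $\|P-\bar P\|_{C^1}\lesssim\kappa^2+\mu^{2+\gamma/2}$ and $\|P\|_{C^2}\lesssim\mu^2$. Since $H=\nabla P\cdot\nu/|\nabla u|^2$ and $\bar P'=(V^+-V^-)g'^2$, the other two estimates follow.
\end{proof}

\subsection{The error function}
On $\Gamma$ define
\[
E=|A|^2+V^{1+\gamma/4},\qquad Z(x)=R^{-N}+\sup_{x_1\in\Gamma}(1+|x-x_1|)^{-N}E(x_1).
\]
Then $Z\le\omega$. At every $x_0\in\Gamma\cap\D$, assumption \eqref{hyp} holds with
\begin{equation}\label{choice}
\kappa^2=Z(x_0),\qquad\mu^2=2Z(x_0)^{1/(1+\gamma/4)},\qquad\text{so that }\mu^{2+\gamma/2}\approx Z(x_0).
\end{equation}
Proposition \ref{toda} therefore gives the Toda system in the form
\begin{equation}\label{Toda}
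|H-V^++V^-|\lesssim Z,\qquad|\nabla A|\lesssim Z^{1/2}\qquad\text{on }\Gamma\cap\D .
\end{equation}

\begin{lem}\label{match}
Let $x_0\in\Gamma\cap\D$, and let $x_1$ lie on the next layer on the positive side, with $|x_1-x_0|\le2\rho^+(x_0)$. Then $V^+(x_0)\le V^+(x_1)+CZ(x_0)$.
\end{lem}
\begin{proof}
Use \eqref{choice}. If $\rho^+(x_0)\ge3\ell$, then $V^+(x_0)\lesssim\mu^3$. Otherwise Lemma \ref{flat} gives $\rho^+(x_1)=\rho^+(x_0)+O(\mu^{3\gamma})$, so the two values of $V^+$ differ by $O(\mu^{2+3\gamma})$.
\end{proof}

\section{Reduction of the stability condition}\label{s4}

\begin{prop}\label{red}
Let $x_*\in\Gamma$ and $r\ge1$ satisfy $B_{10r}(x_*)\subset\D$ and $\rho^+(x_*)\le r$. Let $S$ be the part in $B_{2r}(x_*)$ of the layer through $x_*$, and let $U=2V^+$. There is a function $F\ge0$ on $S$ such that
\begin{gather}
-\Delta_SU+(1-\omega)\frac{|\nabla U|^2}{U}\le U^2+F(U+F)\quad\text{weakly},\label{sub}\\
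\int_SU\zeta^2\le(1+\omega)\int_S|\nabla\zeta|^2+\int_SF\zeta^2\quad\text{for all }\zeta\in C^{0,1}_c(S),\label{stab}\\
\|F\|_{L^p(S)}\lesssim\max_\alpha\|Z\|_{L^p(\Gamma_\alpha\cap B_{10r}(x_*))}\quad\text{for }1\le p\le\infty.\label{FZ}
\end{gather}
\end{prop}

Call the layer through $x_*$ $\Gamma_1$, and call the next one on the positive side $\Gamma_2$. We may assume that $\Gamma_2$ lies above $\Gamma_1$. The vertical gap is $\omega$-Lipschitz, and is comparable to $\rho^+$ up to a factor $1+\omega$. In particular it is at most $1.1r$ over $S$.

\subsection{The equation for the distance}
The function $\rho=\rho^+$ is locally semiconcave on $S$. It is therefore enough to verify \eqref{sub} at points $x$ where $\rho$ is twice differentiable. At such a point the nearest point $\pi x\in\Gamma_2$ is unique. Let $\theta$ be the angle between $\nu(x)$ and $e=(\pi x-x)/\rho=-\nu(\pi x)$. Then $|\nabla\rho|=\sin\theta\le\omega$.

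Choose orthonormal bases of the tangent spaces at $x$ and $\pi x$ which agree except for their first vectors, these making the angle $\theta$. Move both points along the corresponding geodesics. Their distance bounds $\rho$ from above, with equality at the initial time. Summing its second derivatives gives
\[
\Delta_S\rho\le H(\pi x)+H(x)\cos\theta+\frac{(1-\cos\theta)^2}{\rho}\le H(\pi x)+H(x)+\omega|\nabla\rho|^2 .
\]
Lemma \ref{match}, with $x_0=\pi x$, gives $V^+(\pi x)\le V^+(x)+CZ(\pi x)$. Hence \eqref{Toda} yields
\begin{equation}\label{sub0}
-\Delta_SU+(1-\omega)\frac{|\nabla U|^2}{U}\le U^2+CU\big(Z(x)+Z(\pi x)\big).
\end{equation}

Let $S'=\{x:\rho(x)|A(\pi x)|\le1\}$. Outside $S'$ we have $Z(x)\ge(1+\rho)^{-N-2}$, and so $UZ(\pi x)\lesssim e^{-\rho}\lesssim Z(x)^2$. Let $\hat x$ be the point of $\Gamma_2$ vertically above $x$, and put
\[
F(x)=C\big(Z(x)+Z(\hat x)+Z(\pi x)1_{S'}(x)\big).
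\]
Then \eqref{sub0} implies \eqref{sub}.

The map which sends a point of $\Gamma_2$ to the intersection of its normal line with $\Gamma_1$ is $C^1$ and is a left inverse of $\pi$. Its differential at $\pi x$ has norm at most $C(1+\rho|A(\pi x)|)$, which is bounded for $x\in S'$. The area formula gives \eqref{FZ}.

\subsection{The stability inequality}
Let $D_1$ be the vertical distance from $\Gamma_1$ to the next layer below, and $D_2$ that from $\Gamma_2$ to the next layer above, both truncated at $R/100$. Define
\[
\chi=1\ \text{ for }f_1-\tfrac{D_1}2+1\le x_n\le f_2+\tfrac{D_2}2-1,\qquad\chi=0\ \text{ for }x_n\le f_1-\tfrac{D_1}2-1\text{ or }x_n\ge f_2+\tfrac{D_2}2+1,
\]
and let $\chi$ be affine in $x_n$ in between. Then $|\nabla'\chi|\le\omega|\partial_n\chi|$. Regard $\zeta$ as a function of $x'$, and test stability with $\zeta\chi\xi(u)$. By \eqref{LF},
\begin{equation}\label{test}
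-2\int\zeta^2\chi^2P\xi\xi''\le(1+\omega)\int\xi^2\big(\chi^2|\nabla\zeta|^2+\zeta^2|\partial_n\chi|^2\big).
\end{equation}

Fix $x'$ and put $x_j=(x',f_j(x'))$. Split the vertical segment on which $\chi\ne0$ at the midpoint of $x_1$ and $x_2$, into segments $I_1\ni x_1$ and $I_2\ni x_2$. By \eqref{decay}, $v\lesssim e^{-0.9|x_n-f_j|}$ on $I_j$. We claim that
\begin{align}
\int_{I_j}\xi^2&\le\sigma+\omega,\label{v1}\\
-2\int_{I_j}\chi^2P\xi\xi''&\ge2\sigma\big(V^+(x_j)+V^-(x_j)\big)-CZ(x_j),\label{v2}\\
\int_{I_j}\xi^2|\partial_n\chi|^2&\le\tfrac32\sigma V^-(x_j)+CZ(x_j).\label{v3}
\end{align}
The first follows from Lemma \ref{struct}. For the other two we use Section \ref{s3} at $x_0=x_j$, with the choice \eqref{choice}. Along $I_j$ we have $|y|\le|z|$ and $1\le|dx_n/dz|\le1+\omega$.

The part of $I_j$ where $|z|\ge0.9\ell$ contributes $O(\int v^3)=O(\mu^{2.4})$ to \eqref{v2}. On the rest, $\chi=1$. By \eqref{ug} and \eqref{PPbar}, we may replace $P\,(\xi\xi'')(u)$ there by $\bar P\,(\xi\xi'')(g)$, and then extend the integral to $\R$, with a total error $O(Z(x_j))$. Since $(\xi\xi'')(g)=(g''/g')'$,
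\[
-2\int_\R\bar P\,(g''/g')'\,dz=2\sigma(V^++V^-)+2(V^+-V^-)\int_\R g'g''=2\sigma(V^++V^-).
\]
This proves \eqref{v2}.

If $\rho^-\ge3\ell$, the left side of \eqref{v3} is $O(\mu^{2.7})$. Otherwise use Lemma \ref{flat}, and \eqref{ubar} on the negative side. On the support of $\partial_n\chi$ they give
\[
\xi^2=(1+O(\mu^{2\gamma}))\,2\sigma V^-\cosh^2(|z|-\rho^-/2).
\]
The integral is therefore at most $(1+\omega)\frac12\sigma V^-\int_{-1}^1\cosh^2$, and $\frac12\int_{-1}^1\cosh^2<1.41$. This proves \eqref{v3}.

Insert \eqref{v1}--\eqref{v3} into \eqref{test}. The terms containing $V^-$ have a favourable total sign, and we drop them. Lemma \ref{match} gives $V^+(x_2)\ge V^+(x_1)-CZ(x_1)$. Thus
\[
4\sigma\int V^+(x_1)\zeta^2dx'\le(2\sigma+\omega)\int|\nabla\zeta|^2dx'+C\int\big(Z(x_1)+Z(x_2)\big)\zeta^2dx'.
\]
The metric of $S$ is $\omega$-close to the flat one, so \eqref{stab} follows. Proposition \ref{red} is proved.\qed

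\section{Distance bound}\label{s5}

For a function $\phi$ on $\Gamma$, put
\[
\M_p(\phi;x,r)=\max_\alpha\Big(r^{2p-m}\int_{\Gamma_\alpha\cap B_r(x)}|\phi|^p\Big)^{1/p}.
\]
Since $V+Z\le\omega$, we have $\M_p(V+Z;x,r)\lesssim\omega r^2$. So in the next two proofs we may assume $r\ge1/\omega$, for a new quantity $\omega$.

\subsection{An integral estimate}

\begin{prop}\label{Lp}
Let $3\le p<5$, and let $\eta,\eps$ be small in terms of $p$. If $B_{2r}(x)\subset\D$, then
\[
\M_p(V;x,r)\le C,\qquad\M_p(Z;x,r)\le\omega .
\]
\end{prop}
\begin{proof}
We first consider balls with $B_{30r}(x)\subset\D$.

{\bf Step 1.} In the setting of Proposition \ref{red}, let $1\le q<2$ and put
\[
I=\int|\nabla U^q|^2\zeta^2,\qquad J=\int U^{2q+1}\zeta^2,\qquad\mathcal E=\int U^{2q}|\nabla\zeta|^2+F(U+F)U^{2q-1}\zeta^2 .
\]
Following \cite{Fa}, test \eqref{sub} with $U^{2q-1}\zeta^2$ and \eqref{stab} with $U^q\zeta$. This gives
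\[
\frac{2q-\omega}{q^2}I\le J+C\sqrt{I\mathcal E}+\mathcal E,\qquad J\le(1+\omega)I+C\sqrt{I\mathcal E}+C\mathcal E .
\]
Because $2/q>1$, we conclude that
\begin{equation}\label{cacc}
I+J\lesssim\mathcal E .
\end{equation}
Take $2q+1=p$ and replace $\zeta$ by $\zeta^p$. Young's inequality gives $\int U^p\zeta^{2p}\lesssim\int|\nabla\zeta|^{2p}+F^p\zeta^{2p}$.

Now let a layer meet $B_r(x)$ at $x_*$. If $\rho^+(x_*)\le2r$, apply the above with radius $2r$. Otherwise $V^+\lesssim e^{-r}$ on the part of this layer in $B_r(x)$. The same applies to $V^-$. By \eqref{FZ},
\begin{equation}\label{L1}
\M_p(V;x,r)\lesssim1+\M_p(Z;x,30r).
\end{equation}

{\bf Step 2.} We claim that, for $x_0\in\Gamma\cap B_r(x)$,
\begin{equation}\label{conv}
Z(x_0)^p\lesssim r^{-Np}+\int_{\Gamma\cap B_{3r}(x)}(1+|x_0-x_1|)^{-Np}E(x_1)^p\,dx_1 .
\end{equation}
Let $x_1$ realize at least half of the supremum in the definition of $Z(x_0)$. We may assume that $|x_1-x_0|\le r$ and $Z(x_0)\ge2R^{-N}$. The triangle inequality for the weight then gives $Z(x_1)\lesssim E(x_1)$. By \eqref{Toda}, $|\nabla A|\lesssim E(x_1)^{1/2}$ in $B_1(x_1)$, and $\rho^\pm$ are $1$-Lipschitz. Thus $E\gtrsim E(x_1)$ on a ball of fixed radius about $x_1$, and \eqref{conv} follows.

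For $x_0\in\Gamma_\alpha$ and $x_1\in\Gamma_\beta$ we have $|x_0-x_1|\gtrsim|x_0'-x_1'|+|\alpha-\beta|$. Integrate \eqref{conv} over $\Gamma_\alpha$ and sum in $\beta$, to get
\[
\M_p(Z;x,r)\lesssim r^{2-N}+\M_p(E;x,3r).
\]
The equation for the mean curvature of a layer is a small perturbation of Poisson's equation, and the graph oscillates by at most $\omega r$. The interior $W^{2,2p}$ estimate gives
\[
\M_p(|A|^2;x,3r)\lesssim\omega+\M_p(H^2;x,30r).
\]
By \eqref{Toda}, $H^2+V^{1+\gamma/4}\le\omega(V+Z)$. Therefore
\begin{equation}\label{L2}
\M_p(Z;x,r)\le\omega+\omega\,\M_p(V+Z;x,30r).
\end{equation}

{\bf Step 3.} With $K=900$, \eqref{L1} and \eqref{L2} give $\M_p(V+Z;x,r)\le C+\omega\M_p(V+Z;x,Kr)$ whenever $B_{Kr}(x)\subset\D$. Let $M<\infty$ be the supremum of the left side over the balls with $B_{2Kr}(x)\subset\D$. For such a ball, $B_{Kr}(x)$ is covered by a bounded number of balls of radius $r/2$ of the same class. Hence $M\le C+\omega M$, and $M\le C$. Inequality \eqref{L2} and one more covering finish the proof.
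\end{proof}

\subsection{A decay estimate}

\begin{lem}\label{dec}
There are $\vartheta,\delta_0\in(0,1)$ with the following property. Let $\delta\le\delta_0$, and let $\eta,\eps$ be small in terms of $\delta$. If $B_{2r}(x)\subset\D$ and $\M_2(V;x,r)\le\delta$, then $\M_2(V;x,\vartheta r)\le\delta$.
\end{lem}
\begin{proof}
Let a layer meet $B_{\vartheta r}(x)$ at $x_*$, where $\vartheta<1/200$. If $\rho^+(x_*)>r/20$, the contribution of $V^+$ on this layer is at most $\omega$. Otherwise apply Proposition \ref{red} with radius $r/20$. Rescale $r$ to $1$, multiplying $U$ and $F$ by $r^2$, and let $S_s$ be the part of the layer within distance $s$ of $x_*$. On $S_{1/10}$, Proposition \ref{Lp} with $p=3$ gives
\[
\|U\|_{L^2}\lesssim\delta,\qquad\|U\|_{L^3}\lesssim1,\qquad\|F\|_{L^3}\le\omega .
\]
By \eqref{cacc} with $q=1$ and the Sobolev inequality, $\|U\|_{L^{2+2/m}(S_{1/20})}\lesssim\delta$.

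Let $U_1\ge0$ solve $-\Delta_SU_1=U^2+F(U+F)$ in $S_{1/10}$ with zero boundary values. Then $\|U_1\|_{L^1}\lesssim\delta^2$. The function $U-U_1$ is subharmonic, so $U\le C\delta+U_1$ on $S_{1/20}$. Interpolating between $L^1$ and $L^{2+2/m}$, we find $\|(U-C\delta)_+\|_{L^2(S_{1/20})}\lesssim\delta^{1+c}$. The same holds for $V^-$, and so
\[
\M_2(V;x,\vartheta r)\le C\vartheta^2\delta+C\vartheta^{2-m/2}\delta^{1+c}+\omega .
\]
Choose first $\vartheta$ and then $\delta_0$.
\end{proof}

\begin{prop}\label{epsreg}
There is $\delta_1>0$ such that, if $B_{2r}(x_0)\subset\D$ and $\M_2(V;x_0,r)\le\delta_1$, then $G\le64r^{-2}$ on $\Gamma\cap B_{r/4}(x_0)$.
\end{prop}
\begin{proof}
Iterating Lemma \ref{dec}, we have
\begin{equation}\label{small}
\M_2(V;x,s)\le C\delta_1\qquad\text{for }x\in B_{r/2}(x_0),\ s\le r/2 .
\end{equation}
Let $x_1$ maximize $(r/2-|x-x_0|)^2G(x)$ on $\Gamma\cap\overline{B_{r/2}(x_0)}$, and suppose that the maximum exceeds $4$. Put $s=G(x_1)^{-1/2}\ge1/\omega$. Then $G\le4s^{-2}$ in $B_s(x_1)$. Hence in $B_{s/2}(x_1)$ we have $Z\lesssim s^{-2}$, and \eqref{local} with $\kappa=\mu=2/s$ gives $|H|+|\nabla H|\lesssim s^{-2}$.

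The Schauder estimate at scale $s$ gives $|A(x_1)|\lesssim\omega s^{-1}+s^{-3/2}$. It follows that one of $V^\pm(x_1)$, say $V^+(x_1)$, is at least $s^{-2}/3$. Proposition \ref{red} applies with radius $s/20$ and gives $-\Delta_SU\lesssim s^{-4}$. By the mean value inequality, for small $\tau$,
\[
s^{-2}\lesssim(\tau s)^{-m}\int_{S\cap B_{\tau s}(x_1)}U+\tau^2s^{-2}.
\]
Fixing $\tau$, we get $\M_2(V;x_1,s)\ge c$. This contradicts \eqref{small} if $\delta_1$ is small.
\end{proof}

\section{Higher order estimates}\label{s6}

\begin{prop}\label{high}
Suppose that $B_{2r}(x_*)\subset\D$ and $G\le r^{-2}$ on $\Gamma\cap B_{2r}(x_*)$. Then the level sets $\{u=t\}$, $|t|\le1-b$, satisfy
\[
|A|+r^\theta[A]_{C^\theta}\lesssim r^{-1},\qquad|H|\lesssim r^{-2}\qquad\text{in }B_{r/2}(x_*).
\]
If $W$ is smooth, they also satisfy $|\nabla^kA|\lesssim r^{-1-k}$ and $|\nabla^kH|\lesssim r^{-2-k}$ there, for all $k$.
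\end{prop}

For bounded $r$ this follows from Section \ref{s2}. So we may take $r$ large in terms of any fixed parameters. Put $\mu=1/r$ and $\ell=\log r$. The results of Section \ref{s3} apply, with $\kappa=\mu$, at every point of $\Gamma\cap B_{\vartheta r}(x_*)$ for $\vartheta<2$. In particular \eqref{local} gives $|A|\lesssim\mu$ and $|H|+|\nabla H|\lesssim\mu^2$ on the level sets. The first assertion follows by the Schauder estimate at scale $r$. From now on $W$ is smooth.

We write $\phi\prec\Phi$ if, for all $\delta>0$ and $\vartheta<2$, we have $|\phi|\le C_{\delta,\vartheta}\,\mu^{-\delta}\Phi$ in $B_{\vartheta r}(x_*)$. The interpolation inequalities on unit domains give the following principle.
\begin{itemize}
\item[{\bf(I)}] Suppose that each derivative of $\phi$ is bounded independently of $\mu$. Suppose that $\Phi$ is comparable on unit balls and is at least a fixed power of $\mu$. If $\phi\prec\Phi$, then $\nabla^j\phi\prec\Phi$ for all $j$.
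\end{itemize}
It applies up to the boundary of a gap, since the layers are uniformly Lipschitz.

\subsection{Tangential derivatives}
For a layer $x_n=f(x')$, let
\[
w=\sqrt{1+|\nabla f|^2},\qquad h=\Div(\nabla f/w),\qquad Y_i=\partial_i+(\partial_if)\partial_n\quad(i<n).
\]
Thus $h=\pm H$ on the layer. The fields $Y_i$ are tangent to the layer and commute with each other and with $\partial_n$. Let $D(x')$ be the vertical distance to either neighbouring layer. For $k\ge1$ consider the following statement.
\begin{itemize}
\item[{\bf(A$_k$)}] For every layer, $\nabla^jf\prec\mu^{j-1}$ for $1\le j\le k+1$, and $\nabla^jD\prec\mu^j$ for $j\le k$ at the points where $D\le\ell^3$.
\end{itemize}
By (I), it implies $\nabla^jf\prec\mu^{\min\{j-1,k\}}$ for all $j\ge1$. Since $\partial_i=Y_i-(\partial_if)\partial_n$, for a multi-index $\beta$ with $|\beta|\le k$ we have
\begin{equation}\label{comm}
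[Y^\beta,\nabla^j]\phi=\sum_{\beta'<\beta}\ \sum_{1\le i\le j}c_{\beta',i}\,\nabla^iY^{\beta'}\phi,\qquad c_{\beta',i}\prec\mu^{|\beta|-|\beta'|}.
\end{equation}

\begin{lem}\label{Yu}
Assume {\rm(A$_k$)}, and let $|\beta|\le k$ and $j+|\beta|\ge1$. For every fixed $K$,
\[
\nabla^jY^\beta u\prec\mu^{|\beta|}(v+\mu)
\]
at the points of the two closed gaps adjacent to the layer where $|x_n-f|\le K\ell^2$.
\end{lem}
\begin{proof}
We use induction on $|\beta|$, for all $K$ at once. The case $\beta=0$ is known. Apply $Y^\beta$ to the equation. Apart from $W''(u)Y^\beta u$, the terms of $Y^\beta W'(u)$ contain at least two factors of lower order. Together with \eqref{comm}, this gives
\[
LY^\beta u\prec\mu^{|\beta|}(v+\mu).
\]
On the layer itself $Y^\beta u=0$. On the neighbouring layer $\prod_i(Y_i\pm(\partial_iD)\partial_n)^{\beta_i}u=0$. Expanding this identity, (A$_k$) and the induction hypothesis give $Y^\beta u\prec\mu^{|\beta|}$ there.

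By \eqref{ug} and \eqref{decay} we have $|P|\lesssim\mu^\gamma v$. So Lemma \ref{mp} is available for every fixed $\lambda<1$. Apply it to the part of the gap in $B_{\ell^2}(x)$, with
\[
\Phi=C\mu^{|\beta|-\delta}(v^\lambda+\mu)+Ce^{\tau_0(|\cdot-x|-\ell^2)}.
\]
Since $v^\lambda\le\mu^{\lambda-1}(v+\mu)$, and $\delta$ and $1-\lambda$ are arbitrary, we get the estimate for $j=0$. Principle (I) gives it for all $j$.
\end{proof}

\begin{lem}\label{YP}
Assume {\rm(A$_k$)} and let $|\beta|\le k-1$. Then $\nabla^jY^\beta P\prec\mu^{2+|\beta|}$ for all $j$, within distance $\ell$ of the layer. Consequently $\nabla^jY^\beta H\prec\mu^{2+|\beta|}$ at bounded distance from it.
\end{lem}
\begin{proof}
Lemma \ref{Yu} and $|W'(u)|\lesssim v$ give $Y^\beta P\prec\mu^{|\beta|}(v+\mu)^2$. This proves the bound on $Y^\beta P$ at distances between $\ell-2\sqrt\ell$ and $\ell$, where $v\prec\mu$ by \eqref{ug}.

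Any closer point lies on the axis of a cylinder as in Lemma \ref{mp2}, with $T=\ell-\sqrt\ell$, centered at its nearest point on the layer. In this cylinder $|\partial_nu|\approx|\nabla u|\approx v\gtrsim\mu$. Hence Lemma \ref{Yu} gives $Y^\beta\mathbf b\prec\mu^{|\beta|}$. The normal $\nu$ is a smooth function of
\[
\frac{\nabla'u}{\partial_nu}=\frac{Yu}{\partial_nu}-\nabla f .
\]
Since $|\beta|+1\le k$, we also get $Y^\beta\nabla\nu\prec\mu^{1+|\beta|}$.

Apply $Y^\beta$ to \eqref{Peq}, and use \eqref{comm} and induction on $|\beta|$. We obtain $\mathcal LY^\beta P\prec\mu^{2+|\beta|}$ in the cylinder. Lemma \ref{mp2} gives $Y^\beta P\prec\mu^{2+|\beta|}$ on the axis, and (I) gives the bounds on its derivatives. The last assertion follows from \eqref{PH}.
\end{proof}

\begin{lem}\label{allk}
Statement {\rm(A$_k$)} holds for every $k$, and $|\nabla^jf|\lesssim\mu^{j-1}$ for all $j\ge1$.
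\end{lem}
\begin{proof}
Pass to scale $r$ by setting
\[
\tilde f(x')=\mu f(rx'),\qquad\tilde h(x')=rh(rx'),\qquad\tilde D(x')=D(rx').
\]
Then $\tilde f$ is bounded in $C^{1,1}$ up to an additive constant, and its mean curvature is $\tilde h=O(\mu)$. Let $a(\zeta)$ be the Hessian of $\sqrt{1+|\zeta|^2}$. For two consecutive layers $f_1<f_2$ we have
\begin{equation}\label{Deq}
\Div(a(\nabla\tilde f)\nabla\partial_i\tilde f)=\partial_i\tilde h,\qquad\Div(\bar a\nabla\tilde D)=r(\tilde h_2-\tilde h_1),
\end{equation}
where $\bar a=\int_0^1a(\nabla\tilde f_1+s\mu\nabla\tilde D)\,ds$ is Lipschitz. The right side of the second equation is bounded, and $\tilde D>0$. If $\tilde D\le\ell^3$ at a point, Harnack's inequality gives $\tilde D\lesssim\ell^3$ on a disc of fixed radius. The gradient estimate then proves (A$_1$).

Assume (A$_k$). By Lemma \ref{YP}, $\nabla^jh\prec\mu^{2+\min\{j,k-1\}}$ for all $j$. Hence
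\[
\|\tilde h\|_{C^{k-1+s}}\prec\mu^{1-s}\qquad(0\le s\le2).
\]
With $s=1/2$, Schauder estimates bound $\nabla\tilde f$ in $C^{k,1/2}$, with no loss in $\mu$. The coefficients in \eqref{Deq} are therefore bounded in $C^{k,1/2}$. Now take $s=1+\theta$ in the first equation and $s=\theta$ in the second. This gives
\[
\|\nabla\tilde f\|_{C^{k+1,\theta}}+\|\tilde D\|_{C^{k+1,\theta}}\prec\mu^{-\theta}\qquad(0<\theta<1/2).
\]
As $\theta$ is arbitrary, (A$_{k+1}$) follows. The bounds in $C^{k,1/2}$ give the last assertion.
\end{proof}

Near the layer, write the level set $\{u=t\}$ as $x_n=f^t(x')$. Implicit differentiation and Lemma \ref{Yu} give $\nabla^j(f^t-f)\prec\mu^j$. Thus $|\nabla^jf^t|\lesssim\mu^{j-1}$ for $j\ge1$, which proves the estimates for $A$ in Proposition \ref{high}.

\subsection{Expansion of the mean curvature}
Let $D^\pm$ be the vertical distance to the neighbour on the side where $\pm u>0$. Put $\hat V^\pm=a_\pm e^{-D^\pm/w}$. By Lemma \ref{flat}, $\hat V^\pm=V^\pm+O(\mu^{2+\gamma})$. By Lemma \ref{allk}, $\nabla^k\hat V^\pm\prec\mu^{2+k}$; where $D^\pm>\ell^3$, all these derivatives are smaller than every power of $\mu$.

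\begin{lem}\label{expansion}
For $|t|\le1-b$, as functions of $x'$,
\begin{equation}\label{exp}
H(x',f^t(x'))=\hat V^+-\hat V^-+\big(z_0-g^{-1}(t)\big)|A|^2+\mathcal R,\qquad|\nabla^k\mathcal R|\lesssim\mu^{2+k+\gamma/4}
\end{equation}
for all $k\ge0$. Here $A$ is the second fundamental form of the layer.
\end{lem}
\begin{proof}
We already know that $\nabla^k\mathcal R\prec\mu^{2+k}$ for all $k$. By interpolation at scale $r$, it suffices to prove $|\mathcal R|\lesssim\mu^{2+\gamma/3}$.

Let $x_0$ be the point of the layer nearest to $(x',f^t(x'))$, and use the coordinates $(y,z)$ at $x_0$. In $B_{2\ell}(x_0)$, each $\partial_{y_i}$ is a combination of the $Y_j$ with constant coefficients, plus $O(\mu\ell)\partial_n$. So for $|z|\le z_*$, near the axis $y=0$, Lemma \ref{YP} and (I) give
\[
\nabla P\prec\mu^2,\qquad|\nabla_yP|+|\nabla_y^2P|\prec\mu^3,\qquad|\nabla\nu|+|\nu-e_z|\prec\mu .
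\]
For $|z|\le\ell/2+1$ we have $|\nabla u|^2\gtrsim\mu$. There the tangential part of \eqref{PH} gives $\nabla_\nu\nu\prec\mu^2$. Hence $\partial_z\nu\prec\mu^2$, and $\partial_z\nabla\nu\prec\mu^2$ by (I). It follows that $|\nabla\nu|^2-|A(x_0)|^2\prec\mu^3$ on the axis for $|z|\le\ell/2$. For $|z|\ge\ell/2$, both $|\nabla\nu|^2|\nabla u|^2$ and $|A(x_0)|^2g'^2$ are $\prec\mu^3$.

Thus, by \eqref{ug} and \eqref{drift}, equation \eqref{Peq} reduces on the axis to
\[
P_{zz}-2(g''/g')P_z=-|A(x_0)|^2g'^2+O(\mu^{2+\gamma/2}),\qquad|z|\le z_*.
\]
Integrating once gives
\[
P_z=\big(c_0-|A(x_0)|^2z\big)g'^2+O(\mu^{2+\gamma/2}),\qquad c_0=P_z(0)/g'(0)^2=O(\mu^2).
\]
Integrate again from $-z_*$ to $z_*$ and use \eqref{Pb}. This yields
\[
c_0=V^+(x_0)-V^-(x_0)+z_0|A(x_0)|^2+O(\mu^{2+\gamma/3}).
\]
At the level $t$ we have $z=g^{-1}(t)+O(\mu^\gamma)$ and $H=P_z/g'^2+O(\mu^{2+\gamma})$. Finally $|x_0'-x'|\lesssim1$, so changing the base point from $x_0'$ to $x'$ costs $\prec\mu^3$.
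\end{proof}

\subsection{Completion of the proof of Proposition \ref{high}}
By \eqref{exp}, it remains to prove
\begin{equation}\label{sharp}
|\nabla^j\hat V^\pm|\lesssim\mu^{2+j}\qquad\text{for all }j.
\end{equation}
This holds for $j=0$. Suppose that it holds for $j\le k$, for all layers and on all balls $B_{\vartheta r}(x_*)$ with $\vartheta<2$. By \eqref{exp} with $t=0$, the functions $r\tilde h$ are then bounded in $C^k$.

We work at scale $r$, on small concentric discs about a point $y_0$ with $\tilde D(y_0)\le\ell^3$; at other points there is nothing to prove. All derivatives of $\tilde D$ are $\prec1$ on these discs. Let $\tilde\Gamma$ be the graph of $\tilde f$, with second fundamental form $\tilde A$, and let $\varrho=\tilde D/w$. The linearization of the mean curvature is
\[
\Div(a(\nabla\tilde f)\nabla\tilde D)=\Delta_{\tilde\Gamma}\varrho+|\tilde A|^2\varrho+w^{-2}\tilde D\,\nabla\tilde f\cdot\nabla\tilde h .
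\]
The last term and $\bar a-a(\nabla\tilde f)$ are $\prec\mu$ in every $C^j$ norm. So \eqref{Deq} gives
\begin{equation}\label{jac}
\|\Delta_{\tilde\Gamma}\varrho+|\tilde A|^2\varrho\|_{C^k}\lesssim1 .
\end{equation}

Since $\hat V^\pm\lesssim\mu^2$, there is a constant $C_0$ such that $\phi=\varrho-2\ell+C_0\ge1$. By \eqref{jac}, $-\Delta_{\tilde\Gamma}\phi\ge\ell|\tilde A|^2-C$. Green's representation formula therefore gives, on a smaller disc,
\[
\ell\int|\tilde A|^2\lesssim\phi(y_0).
\]
Apply interior estimates to the first equation in \eqref{Deq}, after subtracting the mean of $\partial_i\tilde f$. They give $\|\tilde A\|_{C^k}\lesssim\|\tilde A\|_{L^2}+\|\tilde h\|_{C^{k+1}}$ on a still smaller disc, and the last term is $\prec\mu$. Hence $\ell\,\||\tilde A|^2\|_{C^k}\lesssim\phi(y_0)$, and \eqref{jac} becomes
\[
\|\Delta_{\tilde\Gamma}\phi+|\tilde A|^2\phi\|_{C^k}\lesssim\phi(y_0).
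\]
By Harnack's inequality and interior estimates, $\|\phi\|_{C^{k+1}}\lesssim\phi(y_0)$ near $y_0$. Thus for $j\le k+1$,
\[
|\nabla^je^{-\phi}|(y_0)\lesssim\phi(y_0)^je^{-\phi(y_0)}\lesssim1 .
\]
As $\hat V^\pm$ is a constant multiple of $\mu^2e^{-\phi}$, this is \eqref{sharp} for $j\le k+1$.\qed

\section{Proof of main results}\label{s7}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $p=19/4$. Since $m\le9$, we have $2-m/p>0$. For $x\in\Cy_{0.55R}$ and $r\le R/20$, H\"older's inequality and Proposition \ref{Lp} give
\[
\M_2(V;x,r)\lesssim\M_p(V;x,r)\lesssim(r/R)^{2-m/p}.
\]
So Proposition \ref{epsreg} applies with $r=cR$, and $G\lesssim R^{-2}$ on $\Gamma\cap\Cy_{0.55R}$. This gives $\rho^\pm\ge2\log R-C$. Apply Proposition \ref{high} on balls of radius comparable to $R$, and return to the original variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (i) follows from Proposition \ref{Lp}, since $|A|^2\le Z$ and $|H|\lesssim V+Z$.

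For (ii), let $s=rR$. Call $x\in\Cy_{R/2}$ bad if $\M_2(V;x,8s)>\delta_1$. At any other point, Propositions \ref{epsreg} and \ref{high} give the estimates in $B_{s/2}(x)$. At a bad point, H\"older's inequality gives
\[
\int_{\Gamma\cap B_{8s}(x)}V^p\gtrsim s^{m-2p}.
\]
On the other hand $\int_{\Gamma\cap\Cy_{0.6R}}V^p\lesssim QR^{m-2p}$ by Proposition \ref{Lp}. So a maximal $s$-separated set of bad points has at most $CQ(R/s)^{m-2p}$ elements. The balls of radius $s$ about them cover all bad points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
In case (a), two sheets of the zero set have bounded curvature and do not cross. Hence the normals at two of its points in a ball of radius $s$ agree, up to sign, within $C\sqrt s$. Since $\eps|\nabla u_\eps|\le C$ in the interior, \eqref{F} holds in a rotated cylinder of fixed small size about each point. Theorem \ref{T1} applies after rescaling.

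In case (b), \cite[Theorem 1.1]{L2} states that, near the hyperplane, the zero set consists of $Q$ graphs which are locally bounded in $C^{2,\theta}$. The zero sets converge locally to the hyperplane in the Hausdorff sense \cite[Lemma 2.1]{L2}. Thus the argument for (a) applies locally.

In case (c), stable entire solutions are constant wells or planar heteroclinics \cite{OA}. By compactness, $u_\eps$ is close to a planar heteroclinic at scale $\eps$ near each interior zero. Complete two-sided stable minimal hypersurfaces in $\R^n$, $n\le7$, are flat; see \cite{HLW} and the earlier work cited there. According to \cite[Corollary 1.3]{WW}, these two facts imply local uniform bounds for the curvature of the zero sets. Again (a) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Fix $p<5$. Disjoint graphs with equicontinuous gradients have almost parallel tangent planes at nearby points. So, along a subsequence, each point has a rotated cylindrical neighbourhood of fixed size in which \eqref{F} holds, with the constant $\eta$ of Theorem \ref{T2}. Each layer in this cylinder is accompanied by its own sheet of $\{u_\eps=t_\eps\}$, so there are at most $Q$ layers.

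Apply Theorem \ref{T2}(ii) with $r=2^{-i}$, and pass to a subsequence along which the centers of the balls converge, for every $i$. The points having no neighbourhood with uniform estimates are then covered, for every $i$, by $O(2^{i(n-1-2p)})$ balls of radius $2^{1-i}$. They form a set of dimension at most $n-1-2p$.

Take a diagonal subsequence over countably many cylinders and over $p=5-1/j$. Let $\Sigma$ be the set of points having no neighbourhood with uniform estimates along it. Then $\Sigma$ is relatively closed and has dimension at most $n-11$.
\end{proof}

\appendix
\section{Optimality in dimensions at least eleven}\label{app}

Solutions modelled on the Liouville equation were constructed in \cite{ADW} by a gluing method. Here we give a local construction by barriers, for which stability is automatic.

\begin{prop}
Let $W$ be smooth and $n\ge11$. There is a sequence of stable solutions which satisfies \eqref{F} with $\eta\to0$, and the hypotheses of Corollary \ref{C2} with $Q=2$, such that
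\begin{itemize}
\item[(i)] $\sup|H|/\eps\to\infty$ in every neighbourhood of every point of an $(n-11)$-dimensional ball;
\item[(ii)] $\int_{\{u_\eps=0\}\cap\Cy_{1/2}}|H/\eps|^5\to\infty$.
\end{itemize}
\end{prop}
\begin{proof}
Adding variables preserves stability, so let $n=11$. By \cite{JL}, the radial solution of $-\Delta\log U_1=U_1$ in $\R^{10}$ with $U_1(0)=1$ satisfies $|y|^2U_1<16$ and $|y|^2U_1\to16$ at infinity. Fix a large $K$, and define $\varrho$ by
\[
2a_+e^{-\varrho}=U_K(y):=KU_1(\sqrt Ky).
\]
Hardy's constant in $\R^{10}$ is $16$. So the first Dirichlet eigenvalue of $-\Delta-U_K$ on $\{|y|<3\}$ is positive. Let $0<\varphi\le1$ be its eigenfunction. For small $\delta>0$, the functions $f_\pm(x')=\log R+\frac12(\varrho\pm\delta\varphi)(x'/R)$ satisfy
\[
\pm\big(\Delta f_\pm-a_+e^{-2f_\pm}\big)\le-c\delta\eps^2\qquad\text{for }|x'|\le2R .
\]
Until the last paragraph, constants may depend on $K$.

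Let $q(t)=c_+(W''(g(t))-1)e^t$. Integration by parts gives $\int qg'=-2c_+^2=-\sigma a_+$. Thus $\psi_1=g''$ and $\psi_2=q+a_+g'$ are orthogonal to $g'$. Variation of constants gives bounded solutions of
\[
\phi_i''-W''(g)\phi_i=-\psi_i .
\]
They tend to $0$ at $-\infty$ and to a constant $\phi_i(\infty)$ at $+\infty$, with errors $O(e^{-|t|/2})$ in $C^2$.

For $f=f_\pm$, put $t_1=f-x_n$, $t_2=f+x_n$ and $\Phi_i=\phi_i(t_1)+\phi_i(t_2)-\phi_i(\infty)$. Extend $W$ smoothly to $\R$, and define
\[
u_\pm=g(t_1)+g(t_2)-1+|\nabla f|^2\Phi_1+e^{-2f}\Phi_2\pm\eps^{9/4}.
\]
These functions are even in $x_n$. For $x_n\ge0$ we have $e^{-t_2}\lesssim\eps$ and
\[
W'(g(t_1))+W'(g(t_2))-W'(g(t_1)+g(t_2)-1)=e^{-2f}q(t_1)+O(\eps^3).
\]
Therefore
\[
\Delta u_\pm-W'(u_\pm)=\big(\Delta f-a_+e^{-2f}\big)g'(t_1)\mp\eps^{9/4}W''(g(t_1))+O(\eps^{5/2}).
\]
Since $W''(g)\ge\frac12-Cg'$, for small $\eps$ the function $u_+$ is a strict supersolution and $u_-$ is a strict subsolution.

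For $x_n\ge0$, the terms containing $\Phi_i$ are $O(\eps^2\min\{1,e^{t_1/2}\}+\eps^{5/2})$. This is $o(\delta g'(t_1)+\eps^{9/4})$, because $t_1\le\log R+C$. It follows that $u_-<u_+$, $u_-<1$ and $u_+>-1$. Minimize the energy in $\Cy_{2R}$ among functions between $\max\{u_-,-1\}$ and $\min\{u_+,1\}$, with boundary values between them. The minimizer $u$ is a solution. By the strong maximum principle it does not touch the obstacles, so it is stable.

The solution $u$ differs from $g(f_+-|x_n|)$ by $O(\delta+\eps)$. By interpolation, $|\nabla'u|\lesssim\sqrt{\delta+\eps}$ in $\Cy_R$. Its zero set consists of two graphs, whose vertical distance is $2\log R+\varrho(x'/R)+O(\delta+\eps)$.

Now let $K\to\infty$, choosing $\delta$ and then $\eps$ small enough for each $K$. Then $\eta\to0$ and the slopes of the graphs tend to $0$. Moreover $V^-=0$ and $V^+\gtrsim R^{-2}U_K(x'/R)$, with a constant independent of $K$. Let $R/\sqrt K\le s\le R/10$, and take a ball of radius $s/2$ centered on a layer at $|x'|=s$. On this ball $V^+\gtrsim s^{-2}$, while $\M_3(H-V^+)\le\omega$ by \eqref{Toda} and Proposition \ref{Lp}. Hence $\sup|H|\gtrsim s^{-2}$ and $\int|H|^5\gtrsim1$ there. The choice $s=R/\sqrt K$ proves (i), and summing over dyadic values of $s$ proves (ii).
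\end{proof}

\end{document}
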